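\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,titlesec,hyperref}
\titleformat{\section}[block]{\scshape\Large\filcenter}{\thesection.}{1em}{}
\titleformat{\subsection}[runin]{\normalfont\large\bfseries}{\thesubsection.}{1em}{}[.]
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\upshape(\arabic{enumi})}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{ques}{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\Ainf}{A_{\inf}}
\newcommand{\BdR}{B_{\mathrm{dR}}}
\newcommand{\calg}{\mathcal{G}}
\newcommand{\calh}{\mathcal{H}}
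\newcommand{\call}{\mathcal{L}}
\newcommand{\frt}{\mathfrak{t}}
\newcommand{\frl}{\mathfrak{l}}
\newcommand{\frd}{\mathfrak{d}}
\newcommand{\frn}{\mathfrak{n}}
\newcommand{\fl}{\mathrm{fl}}
\newcommand{\iso}{\xrightarrow{\,\sim\,}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\Nm}{Nm}

\title{\textsc{Bloch--Kato Selmer groups over highly ramified fields}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-10mm}

\noindent\textsc{Abstract.}
Let $T$ be a lattice in a de Rham representation, with arbitrary Hodge--Tate weights, of the absolute Galois group of a $p$-adic field $K$.
We determine the Bloch--Kato Selmer group of $T$ modulo $p^m$ over a finite extension $L/K$, up to an error which becomes negligible compared with $[L:\QQ_p]$ as $L$ grows.
It consists of the units whose logarithm lies in the positive part of the Hodge--Tate decomposition, and it is also the flat cohomology of a finite flat group scheme attached to $T$.
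We deduce that the Galois group together with the Selmer groups modulo $p$ of a single representation determines $K$, provided that the representation fails the Panchishkin condition.
For odd $p$, this yields the absolute geometrically pro-$p$ Grothendieck conjecture for isomorphisms preserving decomposition groups.

\section{Introduction}

Let $p$ be any prime, $K$ a finite extension of $\QQ_p$, and $T$ a $G_K$-stable lattice in a de Rham representation $V$ of $G_K$.
For each finite extension $L/K$, Bloch and Kato \cite{BK} singled out the \textit{crystalline part} $H^1_f(L,T)$ of $H^1(L,T)$.
Its image $H^1_f(L,T/p^m)$ in $H^1(L,T/p^m)$ is the local condition used in descent and in Iwasawa theory.

If $T$ is the Tate module of a $p$-divisible group $\calg$, then this condition has two classical descriptions.
It is the flat cohomology of $\calg[p^m]$.
It is also the Kummer image of the points of $\calg$, which Tate \cite[Section 4]{Tat} described as systems of units whose logarithm lies in a Hodge--Tate component of $V$.
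Other weights admit no $p$-divisible group over $O_K$, which suggests the following:

\begin{ques}
Can one describe $H^1_f(L,T/p^m)$ in such terms for arbitrary Hodge--Tate weights, with estimates that survive as $L$ becomes more ramified?
\end{ques}

Over a fixed field, the crystalline part is computed after inverting $p$ by syntomic complexes.
Abhinandan \cite{Abh} built one from Wach modules for unramified $K$, Bhatt and Lurie \cite{Bha} used $F$-gauges, and Du and Zhao \cite{DZ} gave a complex for ramified $K$.
For crystalline $T$, integral results are known under restrictions on the weights or on the ramification (see \cite{IM, CGM, DZ}).
Without such restrictions, Min \cite{Min} compares syntomic cohomology with $H^1_f$ up to a power of $p$ depending on the ramification index.
At the other extreme, Coates and Greenberg \cite{CG}, Berger \cite{Ber} and Ponsinet \cite{Pon24} computed Selmer groups over certain infinite extensions, where the answer only involves a quotient of $V$.
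This article treats the finite layers between the two extremes.
We show that over these fields both classical descriptions hold in all weights, up to a negligible error.

\subsection{Selmer groups and the Hodge--Tate decomposition}

Write $[L] := [L:\QQ_p]$, and let $\ell$ denote the length of a $\ZZ_p$-module.
For subgroups $A$ and $B$ of a finite abelian $p$-group, set
\[
\dist(A,B) := \ell\big((A+B)/(A\cap B)\big).
\]
A statement holds for \textit{large} $L$ if it holds for all $L$ containing some fixed finite extension of $K$.
A function of $L$ is $o([L])$ if, for each $\epsilon>0$, it is bounded by $\epsilon[L]$ for large $L$.

Let $C$ be the completion of $\Kbar$, and give $\QQ_p(1)$ the Hodge--Tate weight $1$.
Let $n := \dim V$, and let $d$ be the number of positive weights of $V$.
Up to bounded terms, $H^1(L,T/p^m)$ has length $mn[L]$ and $H^1_f(L,T/p^m)$ has length $md[L]$.
Denote by
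\[
\frt \subset C\otimes T(-1)
\]
the twist by $(-1)$ of the sum of the components of positive weight of $C\otimes V$.
Call two subspaces of $C\otimes T(-1)$ \textit{congruent modulo $p^j$} if their intersections with $O_C\otimes T(-1)$ agree modulo $p^j$.

Suppose that $L$ contains $K_N := K(T/p^N,\mu_{p^N})$, where $N\geqslant 2$.
Then there is an $L$-subspace $\frt_L\subset L\otimes T(-1)$ of dimension $d$ whose $C$-span is congruent to $\frt$ modulo $p^{N-2}$ (see Section \ref{subsec:units}).
Choose one, set $U_L := 1+\mathfrak{m}_L$, and for $m\leqslant N$ let $H^1_{\log}(L,T/p^m)$ be the image of
\[
\{u\in U_L\otimes_{\ZZ_p} T(-1) \textrm{ such that } \log u\in\frt_L\}
\]
under the Kummer map.
The following is our first main theorem.

\begin{thm}[Theorem \ref{thm:units}]\label{intro:units}
There is a constant $c$, depending only on $T$, such that for all $L\supset K_N$ and all $1\leqslant m\leqslant N/2$,
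\[
\dist\big(H^1_f(L,T/p^m),\,H^1_{\log}(L,T/p^m)\big)\leqslant \frac{c\,m}{N}\,[L].
\]
\end{thm}

By Scholze and Weinstein \cite{SW}, the pair $(T,\frt)$ comes from a $p$-divisible group $\calg$ over $O_C$.
It need not descend to a finite extension of $K$.
However, for large $L$, its $p^m$-torsion has a canonical model $\calh_m$ over $O_L$ with generic fibre $T/p^m$ (see Section \ref{subsec:flat}).

\begin{thm}[Theorem \ref{thm:flat}]\label{intro:flat}
For each $m\geqslant 1$, we have
\[
\dist\big(H^1_f(L,T/p^m),\,H^1_{\fl}(O_L,\calh_m)\big)=o([L]).
\]
\end{thm}

Both theorems rest on a property of the inclusion $L\subset\BdR^+$.
If $L$ is highly ramified, then for $y$ in a subgroup of $O_L$ of index at most $p^{3k[L]}$, the element $yt^k$ of $\BdR^+/t^{k+1}$ is very close to an element of $L$ (see Proposition \ref{prop:taylor}).
So a tangent vector of weight $k+1$ can imitate a tangent vector of weight $1$.
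The bound on the index is independent of the precision $p^N$, so the error almost disappears when we reduce from $p^N$ to $p^m$ (see Proposition \ref{prop:comparison}).

\begin{rem}
These results are asymptotic, and they do not determine the Selmer group over a given field.
Some error term is unavoidable.
Take $p$ odd, $T=\ZZ_p(2)$ and $\mu_p\subset L$.
Then $H^1_{\fl}(O_L,\calh_1)$ is the annihilator of the unramified character of order $p$, whereas $H^1_f(L,T/p)$ is the annihilator of the character of the first layer of $L(\mu_{p^\infty})/L$.
\end{rem}

\subsection{Reconstruction of the base field}

Recall that $V$ is \textit{Panchishkin} if it has a subrepresentation $V^+$ with positive weights such that $V/V^+$ has non-positive weights.
In that case $H^1_f(L,V)$ is close to the image of $H^1(L,V^+)$, so it can be described by group theory alone.
In every other case, the Selmer groups remember the field.

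Let $K'$ be another finite extension of $\QQ_p$, and let $\alpha\colon G_K\iso G_{K'}$ be an isomorphism of profinite groups.
It is called \textit{geometric} if it is induced by a field isomorphism $\Kbar\iso\Kbar{}'$ carrying $K$ to $K'$.
Non-geometric isomorphisms exist, even between the Galois groups of non-isomorphic fields (see \cite{JR}).
Write $L'$ for the extension of $K'$ corresponding to $L$.

\begin{defi}\label{defi:matches}
Let $T'$ be a lattice in a de Rham representation of $G_{K'}$.
Any $\FF_p$-linear isomorphism $T/p\iso T'/p$ identifies $H^1(L,T/p)$ with $H^1(L',T'/p)$ for large $L$.
We say that $\alpha$ \textit{matches the Selmer groups} of $T$ and $T'$ if, for some such isomorphism,
\[
\dist\big(H^1_f(L,T/p),\,H^1_f(L',T'/p)\big)=o([L]).
\]
\end{defi}

\begin{thm}[Theorem \ref{thm:rigidity}]\label{intro:rigidity}
There exists $T'$ such that $\alpha$ matches the Selmer groups of $T$ and $T'$ if and only if $V$ is Panchishkin or $\alpha$ is geometric.
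\end{thm}

Mochizuki \cite{Moc97} showed that $\alpha$ is geometric if it preserves the ramification filtration.
Building on \cite{Moc12}, Hoshi \cite{Hos} showed the same if $\alpha$ preserves the class of all Hodge--Tate representations, and our proof ends with his criterion.
That Selmer groups detect ramification is also the theme of Ponsinet's characterisation of perfectoid fields \cite{Pon25}.
Here Theorem \ref{intro:flat} reduces us to norm maps of formal groups, which we estimate by the methods of Tate \cite{Tat}, Mazur \cite{Maz} and Hazewinkel \cite{Haz}.

\begin{cor}[Corollaries \ref{cor:abelian} and \ref{cor:curves}]\label{intro:cor}
\leavevmode
\begin{enumerate}
\item Let $A/K$ and $A'/K'$ be abelian varieties, with $A$ not ordinary.
If there is an $\alpha$-equivariant isomorphism of groups $A(\Kbar)\iso A'(\Kbar{}')$, then $\alpha$ is geometric.
\item Let $p$ be odd, and let $X/K$ and $X'/K'$ be hyperbolic curves.
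An isomorphism of their geometrically pro-$p$ fundamental groups which preserves the decomposition groups of closed points and cusps comes from an isomorphism of schemes.
\end{enumerate}
\end{cor}

\begin{rem}
Mochizuki \cite[Section 2]{Moc13} proved a statement like Corollary \ref{intro:cor} (2) for geometrically pro-$\Sigma$ groups, where $\Sigma$ contains $p$ and a second prime.
Tsujimura \cite{Tsu} treats the pro-$p$ problem for curves of genus $0$.
\end{rem}

\subsection{Outline of the paper}

Section \ref{sec:reps} collects the standard facts that we use.
In Section \ref{sec:selmer}, we study the inclusion $L\subset\BdR^+$ and prove Theorems \ref{intro:units} and \ref{intro:flat}.
In Section \ref{sec:rigidity}, we estimate norm indices and prove Theorem \ref{intro:rigidity} and Corollary \ref{intro:cor}.

\section{\texorpdfstring{$p$}{p}-adic representations}\label{sec:reps}

Normalise the valuation $v$ of $C$ by $v(p)=1$.
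Let $e_L$ and $f_L$ be the absolute ramification index and the residue degree of $L$, and let $\frd(M/L)$ be the valuation of the different of $M/L$.
Let $\chi$ be the cyclotomic character.
Note that $\dist$ is a metric, that it bounds the difference of lengths, and that taking images does not increase it.

We use Ax's theorem \cite{Ax} in the following form, which is uniform in $L$.
If $y\in C$ and $v(gy-y)\geqslant s$ for all $g\in G_L$, then $v(y-y_0)\geqslant s-2$ for some $y_0\in L$.

\subsection{Period rings}\label{subsec:periods}

Let $\Ainf$, $B_{\mathrm{cris}}^+$, $\BdR^+$, $\theta$ and $t=\log[\varepsilon]$ be as in \cite{Fon}.
We identify $t^{-1}\BdR^+/\BdR^+$ with $C(-1)$, so that $O_C(-1)=t^{-1}O_C$.
Fix an integer $h\geqslant 1$ which bounds the weights of $V$ from above.
We have the fundamental exact sequence of Banach spaces (see \cite[Th\'eor\`eme 6.4.1]{FF})
\[
0\longrightarrow\QQ_p\longrightarrow t^{-h}(B_{\mathrm{cris}}^+)^{\varphi=p^h}\longrightarrow t^{-h}\BdR^+/\BdR^+\longrightarrow 0,
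\]
where the image of $t^{-h}\Ainf$ is a unit ball of the last term.
Choose a Galois-stable open bounded lattice $\mathcal{E}$ in the middle term, scaled so that $\mathcal{E}\cap\QQ_p=\ZZ_p$.
Its image $\call$ is open by the open mapping theorem, and we get an exact sequence
\begin{equation}\label{eq:lattice}
0\longrightarrow\ZZ_p\longrightarrow\mathcal{E}\longrightarrow\call\longrightarrow 0.
\end{equation}

For a finite free $\ZZ_p$-representation $T_1$ of $G_L$, let $\delta\colon(\call\otimes T_1)^{G_L}\to H^1(L,T_1)$ be the connecting map.
We write $\exp$ for the map obtained by inverting $p$, since it induces the Bloch--Kato exponential.
As $\call$ is torsion free, \eqref{eq:lattice} stays exact after tensoring with $T_1/p^N$.
Hence \textit{the reduction of $\delta(x)$ modulo $p^N$ depends only on the $G_L$-module $T_1/p^N$ and on the image of $x$ in $\call\otimes T_1/p^N$.}

\subsection{Bloch--Kato Selmer groups}\label{subsec:bk}

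Let $w_1\geqslant\dots\geqslant w_n$ be the weights of $V$, so that $w_i>0$ exactly for $i\leqslant d$.
Choose a $K$-basis $\beta_1,\dots,\beta_n$ of $D_{\mathrm{dR}}(V)$ adapted to the filtration.
Then the $t^{w_i}\beta_i$ form a basis of $\BdR^+\otimes V$.
The vectors $v_i:=\theta(t^{w_i}\beta_i)$ form a basis of $C\otimes V$, with $g(v_i)=\chi(g)^{w_i}v_i$, and
\[
\frt=\textstyle\bigoplus_{i\leqslant d}C\,t^{-1}v_i.
\]
We scale the $\beta_i$ so that $v_i\in O_C\otimes T$, and we set $\frt^\circ:=\frt\cap(O_C(-1)\otimes T)$.
The representation $V$ is Panchishkin if and only if $\frt=C\otimes V^+(-1)$ for some $\QQ_p$-subspace $V^+\subset V$, because such a subspace is automatically $G_K$-stable.

The group $H^1_f(L,T)$ is the preimage of $H^1_f(L,V)$.
The latter contains $\exp(\sum_{i\leqslant d}L\beta_i)$ and has dimension $d[L]+\dim V^{G_L}$ (see \cite[Corollary 3.8.4]{BK}).
The torsion submodule of $H^1(L,T)$ is a quotient of $(V/T)^{G_L}$, so it is generated by $n$ elements.
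By Tate duality, $H^2(L,T)$ is also generated by $n$ elements.
In particular,
\begin{equation}\label{eq:length}
\ell\big(H^1_f(L,T/p^m)\big)\leqslant m(d[L]+2n).
\end{equation}
The module $\Lambda:=H^1(L,T)/H^1_f(L,T)$ is free, and for each $N$ we have an exact sequence
\begin{equation}\label{eq:singular}
0\longrightarrow\Lambda/p^N\longrightarrow H^1(L,T/p^N)/H^1_f(L,T/p^N)\longrightarrow H^2(L,T)[p^N]\longrightarrow 0.
\end{equation}

\subsection{\texorpdfstring{$p$}{p}-divisible groups}\label{subsec:pdiv}

Let $\calg_1$ be a $p$-divisible group over $O_C$ with Tate module $T_1$.
Differentiating homomorphisms $\calg_1\to\mu_{p^\infty}$ gives Tate's map
\[
\iota\colon\Lie\calg_1\longrightarrow O_C(-1)\otimes T_1.
\]
Its reduction modulo $p^N$ depends only on $\calg_1[p^N]$, since the cotangent space of $\calg_1[p^N]$ is that of $\calg_1$ modulo $p^N$.
By \cite[Theorem B]{SW}, sending $\calg_1$ to $(T_1,\,C\cdot\iota(\Lie\calg_1))$ is an equivalence onto the category of pairs consisting of a finite free $\ZZ_p$-module $T_1$ and a subspace of $C(-1)\otimes T_1$.

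Suppose that $\calg_1$ is defined over $O_L$, and let $F$ be its formal group, of dimension $d_F$.
Write $F(L)$ for the group of points with coordinates in $\mathfrak{m}_L$.
For real $a>0$, let $F_a(L)$ be the subgroup of points whose coordinates have valuation at least $a$.
Then
\begin{equation}\label{eq:count}
d_F\,(a[L]-f_L)\leqslant\ell\big(F(L)/F_a(L)\big)\leqslant d_F\,a[L].
\end{equation}
For an integer $a\geqslant 2$, the logarithm identifies $F_a(L)$ with $p^a\Lie F$.
The Kummer class of $x\in F(L)$ has image $\exp(\iota(\log x))$ in $H^1(L,T_1[1/p])$ (see \cite[Example 3.10.1]{BK}).

\section{Selmer groups and the Hodge--Tate decomposition}\label{sec:selmer}

In this section, we compare the Selmer groups of $T$ with those of representations having weights $0$ and $1$.

\subsection{Algebraic numbers in \texorpdfstring{$\BdR^+$}{BdR+}}

The position of $\Kbar$ inside $\BdR^+$ is governed by higher derivatives, an idea due to Fontaine and Colmez (see \cite{Fon, Col}).
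We need a version at finite level with a uniform bound.

\begin{prop}\label{prop:taylor}
Let $k\geqslant 0$ and $N\geqslant 1$, and suppose that $L$ contains $\mu_{p^{N+k+4}}$.
Let $Y_k$ be the group of those $y\in O_L$ for which there exists $x\in L$ with
\[
x\equiv y\,t^k \mod p^N\Ainf+t^{k+1}\BdR^+.
\]
Then $Y_k$ contains $p^NO_L$, and $\ell(O_L/Y_k)\leqslant 3k[L]$.
\end{prop}

\begin{proof}
The first claim follows by taking $x=0$, since $t\equiv[\varepsilon]-1$ modulo $t^2$.
Let $W$ be the ring of Witt vectors of the residue field of $L$.
Let $\pi$ be a uniformiser of $L$, with Eisenstein polynomial $E\in W[u]$ of degree $e=e_L$.
The $E$-adic completion of $W[u][1/p]$ is $L[[E]]$.
Sending $u$ to $[\pi^\flat]$ embeds it $L$-linearly into $\BdR^+$, and the image $\xi$ of $E$ generates the kernel of $\theta$ on $\Ainf$.

\textit{Step 1: a derivation with small cokernel.}
Set $\partial:=u\,\frac{d}{du}$, and write $\partial E=p^sP$ with $P\in W[u]$ not divisible by $p$.
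The polynomial $P$ involves only $u,\dots,u^e$, so the nonzero terms of $P(\pi)$ have distinct valuations, and $v(P(\pi))\leqslant 1$.
As $v(\pi E'(\pi))\geqslant\frd(L/\QQ_p)\geqslant N+k+3$, we get
\[
s\geqslant N+k+2.
\]
The leading coefficient of $\partial E$ is $e$, so we also have $s\leqslant v(e)\leqslant e$.

Let $R\subset L[[E]]$ be the ring of all series $\sum_{j\geqslant 0}a_j(E/p)^j$ with $a_j\in W[u]$.
Then $R/(E/p)=O_L$, and $R$ is stable under $\partial$.
Choose $Q\in W[u]$ with $P(\pi)Q(\pi)=p$.
Then $PQ/p$ lies in $1+(E/p)W[u]\subset R^\times$, so $p/P$ lies in $R$.
Hence
\[
\nabla:=\tfrac{p}{P}\,\partial=p^{s+1}\tfrac{d}{dE}
\]
is a derivation of $R$.
Since $\nabla(E/p)=p^s$, it induces a derivation $\overline{\nabla}=Q(\pi)\partial$ of $O_L/p^s$.

In the basis $1,\pi,\dots,\pi^{e-1}$ of $O_L/p^s$, the operator $\partial$ is diagonal with entries $0,1,\dots,e-1$.
Its cokernel therefore has length at most $f_L\big(s+v((e-1)!)\big)\leqslant 2[L]$.
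The cokernel of multiplication by $Q(\pi)$ has length at most $[L]$.
It follows that
\begin{equation}\label{eq:coker}
\ell\big(\operatorname{coker}\overline{\nabla}{}^k\big)\leqslant 3k[L].
\end{equation}

\textit{Step 2: Taylor's formula.}
For $a\in W[u]$, the identity $a(\pi)=\sum_{i\geqslant 0}\frac{(-E)^i}{i!}\frac{d^ia}{dE^i}$ holds in $L[[E]]$.
Set $x:=(-1)^k\,k!\,p^{(s+1)k}a(\pi)\in L$.
Modulo $E^{k+1}$, we get
\[
x\equiv E^k\nabla^ka+\sum_{i<k}(-1)^{k+i}\,\frac{k!}{i!}\,p^{(s+1)(k-i)}E^i\nabla^ia.
\]
The sum lies in $p^{s+1}R$, and the image of $R$ in $\BdR^+/\xi^{k+1}$ lies in that of $p^{-k}\Ainf$.
Therefore
\begin{equation}\label{eq:taylor}
x\equiv\theta(\nabla^ka)\,\xi^k \mod p^N\Ainf+t^{k+1}\BdR^+.
\end{equation}

\textit{Step 3: from $\xi$ to $t$.}
Let $\omega:=\theta(t/\xi)\in O_C$.
For $g\in G_L$, we have $g[\pi^\flat]=[\varepsilon]^b[\pi^\flat]$ for some $b\in\ZZ_p$, and hence
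\[
\theta(g(\xi)/\xi)=1+b\,\omega\,p^sP(\pi).
\]
So $g(\omega)\equiv\chi(g)\omega\equiv\omega$ modulo $p^{N+2}$.
By Ax's theorem, $\omega\equiv\omega_0$ modulo $p^N$ for some $\omega_0\in O_L$.

Now let $y\in O_L$ be such that the class of $y\omega_0^k$ in $O_L/p^s$ lies in the image of $\overline{\nabla}{}^k$.
Then $\theta(\nabla^ka)\equiv y\omega^k$ modulo $p^NO_C$ for some $a\in W[u]$, and \eqref{eq:taylor} shows that $y$ is in $Y_k$.
The bound now follows from \eqref{eq:coker}.
\end{proof}

\subsection{Comparing exponential maps}

Choose integers $a_0\geqslant 0$ and $b_0\geqslant 2$ such that
\[
p^{a_0}\frt^\circ\subset\textstyle\bigoplus_{i\leqslant d}O_C\,t^{-1}v_i,\qquad p^{b_0}O_C(-1)\subset\call,\qquad p^{b_0}\Ainf\,\beta_i\subset\call\otimes T\quad(i\leqslant d),
\]
where the last inclusion is read modulo $\BdR^+\otimes V$.
This is possible because $\call$ is open.
Set $c_0:=a_0+b_0$, and note that $c_0$ is independent of $L$.

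\begin{prop}\label{prop:comparison}
There is a constant $c_1$, depending only on $T$, with the following property.
Let $N>m\geqslant 1$, and let $L$ contain $K(\mu_{p^{N+h+3}})$.
Let $T_1$ be a finite free $\ZZ_p$-representation of $G_L$, equipped with a $G_L$-equivariant isomorphism $T_1/p^{N+2}\iso T/p^{N+2}$.
Let $\frl\subset(O_C(-1)\otimes T_1)^{G_L}$ and $A\subset H^1(L,T_1)$ be $\ZZ_p$-submodules such that:
\begin{enumerate}
\item modulo $p^{N+2}$, the image of $\frl$ is contained in the image of $\frt^\circ$;
\item the classes in $A$ whose image in $H^1(L,T_1[1/p])$ lies in $\exp(p^{c_0}\frl)$ form a subgroup of index at most $p^{c_0n[L]}$;
\item the image $A_m$ of $A$ in $H^1(L,T/p^m)$ has length at least $m(d[L]-n)$.
\end{enumerate}
Then $\dist\big(A_m,H^1_f(L,T/p^m)\big)\leqslant c_1m[L]/(N-m)$.
\end{prop}

\begin{proof}
\textit{Step 1: comparison modulo $p^N$.}
Let $\zeta\in\frl$, and choose $z\in\frt^\circ$ congruent to $\zeta$ modulo $p^{N+2}$.
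Write
\[
p^{a_0}z=\textstyle\sum_{i\leqslant d}y_i\,t^{-1}v_i,\qquad y_i\in O_C.
\]
Modulo $p^{N+2}\frt^\circ$, the element $z$ is well defined and $G_L$-invariant.
Since $\chi\equiv 1$ modulo $p^{N+2}$ on $G_L$, each $y_i$ is well defined and $G_L$-invariant modulo $p^{N+2}$.
By Ax's theorem, $\zeta\mapsto(y_i)_i$ defines a homomorphism $\frl\to(O_L/p^N)^d$.
Let $\frl'$ be the preimage of $\prod_{i\leqslant d}Y_{w_i-1}/p^NO_L$.
By Proposition \ref{prop:taylor}, we have $\ell(\frl/\frl')\leqslant 3dh[L]$.

Suppose that $\zeta$ is in $\frl'$.
Choose $x_i\in L$ with $x_i\equiv y_it^{w_i-1}$ modulo $p^N\Ainf+t^{w_i}\BdR^+$.
Consider the $G_L$-invariant element
\[
x:=p^{b_0}\textstyle\sum_{i\leqslant d}x_i\beta_i\ \in\ (t^{-h}\BdR^+/\BdR^+)\otimes V.
\]
In this quotient $t^{w_i-1}\beta_i=t^{-1}v_i$ and $t^{w_i}\beta_i=0$.
So, by the choice of $b_0$,
\[
x\equiv p^{c_0}z \mod p^N\call\otimes T.
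\]
Thus $x$ lies in $(\call\otimes T)^{G_L}$, and it has the same image as $p^{c_0}\zeta$ in $\call\otimes T/p^N=\call\otimes T_1/p^N$.
By Section \ref{subsec:periods}, the classes $\delta(p^{c_0}\zeta)$ and $\delta(x)$ agree in $H^1(L,T/p^N)$.
As $\delta(x)$ lies in $H^1_f(L,T)$, we conclude that $\delta(p^{c_0}\frl')$ maps into $H^1_f(L,T/p^N)$.

Let $I$ be the image of $A$ in the middle term of \eqref{eq:singular}.
The subgroup in (2) is contained in the sum of $\delta(p^{c_0}\frl)$ and the torsion submodule of $H^1(L,T_1)$.
The image of the latter modulo $p^N$ has length at most $nN$, and $N\leqslant[L]$.
Hence
\[
\ell(I)\leqslant c_2[L],\qquad\textrm{where } c_2:=c_0n+3dh+n.
\]

\textit{Step 2: reduction modulo $p^m$.}
Write $I_0:=I\cap(\Lambda/p^N)$ as a direct sum of cyclic groups.
At most $c_2[L]/(N-m)$ of them have order greater than $p^{N-m}$.
The others map to zero in $\Lambda/p^m$, because $\Lambda$ is free.
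Moreover, $I/I_0$ is generated by $n$ elements, by \eqref{eq:singular}.
Writing $H:=H^1_f(L,T/p^m)$, we deduce that
\[
\ell\big(A_m/(A_m\cap H)\big)\leqslant m\Big(\frac{c_2[L]}{N-m}+n\Big).
\]
Finally, $\dist(A_m,H)=2\,\ell(A_m/(A_m\cap H))+\ell(H)-\ell(A_m)$.
By \eqref{eq:length} and (3), we have $\ell(H)-\ell(A_m)\leqslant 3mn$.
So $c_1:=2c_2+5n$ has the required property.
\end{proof}

\subsection{Description by units}\label{subsec:units}

Suppose that $L$ contains $K_N=K(T/p^N,\mu_{p^N})$.
For a suitably ordered basis of $T(-1)$, the direct summand $\frt^\circ$ is the graph of a matrix with entries in $O_C$.
Since $\frt^\circ$ is Galois stable, these entries are $G_L$-invariant modulo $p^N$.
So Ax's theorem provides a subspace $\frt_L$ as in the introduction.
Any such subspace may be used to define $H^1_{\log}$.

\begin{thm}\label{thm:units}
There is a constant $c$, depending only on $T$, such that for all $L\supset K_N$ and all $1\leqslant m\leqslant N/2$,
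\[
\dist\big(H^1_f(L,T/p^m),\,H^1_{\log}(L,T/p^m)\big)\leqslant c\,m[L]/N.
\]
\end{thm}

\begin{proof}
The group $H^1(L,T/p^m)$ has length at most $3mn[L]$.
So, after enlarging $c$, we may assume that $N\geqslant 4(h+3)$.
We apply Proposition \ref{prop:comparison} with $N-h-3$ in place of $N$.

Let $T_0$ be the $\ZZ_p$-module $T(-1)$ with the trivial Galois action, and set
\[
T_1:=\ZZ_p(1)\otimes T_0,\qquad \frl:=\frt_L\cap(O_L\otimes T_0),\qquad A:=\{u\in U_L\otimes T_0 : \log u\in\frt_L\}.
\]
Then $T_1/p^N=T/p^N$ as $G_L$-modules, and $A\subset H^1(L,T_1)$ by Kummer theory.
Condition (1) holds because $N-h-1\leqslant N-2$.
The logarithm maps $A\cap\big((1+p^{c_0}O_L)\otimes T_0\big)$ onto $p^{c_0}\frl$, which gives (2).
The submodule $A\subset H^1(L,T_1)$ is saturated of rank $d[L]$, which gives (3).
Since $N-h-3-m\geqslant N/4$, the claim follows.
\end{proof}

\subsection{Description by flat cohomology}\label{subsec:flat}

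Let $\calg$ be the $p$-divisible group over $O_C$ attached to $(T,\frt)$.
It has height $n$ and dimension $d$.
The coordinate ring of $\calg[p^m]$ is a free $O_C$-lattice in the algebra of functions $T/p^m\to C$.
As $\Kbar$ is dense in $C$, this lattice has a basis consisting of $\Kbar$-valued functions.
For large $L$, these functions take values in $L$, and $G_L$ acts trivially on $T/p^m$.
The $L$-valued functions in the lattice then form a Hopf order over $O_L$.
Its spectrum $\calh_m$ is a model of $\calg[p^m]$ with generic fibre $T/p^m$, and its formation commutes with enlarging $L$.
A torsor under $\calh_m$ is finite over $O_L$, so $H^1_{\fl}(O_L,\calh_m)$ injects into $H^1(L,T/p^m)$.

By flat descent, $\calh_m$ is a truncated Barsotti--Tate group.
Over a complete noetherian local ring with perfect residue field, every such group is a truncation of a $p$-divisible group (see \cite[Th\'eor\`eme 4.4]{Ill}).
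Let $\calg_1$ be any $p$-divisible group over $O_L$ with $\calg_1[p^m]=\calh_m$, and let $F$ be its formal group.
By the connected-\'etale sequence, the kernel and the cokernel of the Kummer map
\begin{equation}\label{eq:kummer}
F(L)/p^m=H^1_{\fl}(O_L,\calh_m^\circ)\longrightarrow H^1_{\fl}(O_L,\calh_m)
\end{equation}
both have length at most $mn$.

\begin{thm}\label{thm:flat}
For each $m\geqslant 1$, we have $\dist\big(H^1_f(L,T/p^m),\,H^1_{\fl}(O_L,\calh_m)\big)=o([L])$.
\end{thm}

\begin{proof}
Fix $N>m$, and let $L$ be so large that it contains $\mu_{p^{N+h+3}}$ and $\calh_{N+2}$ is defined over $O_L$.
Choose $\calg_1$ with $\calg_1[p^{N+2}]=\calh_{N+2}$.
We apply Proposition \ref{prop:comparison} to its Tate module $T_1$, to $\frl:=\iota(\Lie F)$, and to the Kummer image $A$ of $F(L)$.

Condition (1) holds because $\calg_1$ and $\calg$ have the same map $\iota$ modulo $p^{N+2}$.
The Kummer classes of $F_{c_0}(L)$ map into $\exp(p^{c_0}\frl)$, so (2) follows from \eqref{eq:count}.
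The $\ZZ_p$-module $F(L)$ has rank $d[L]$, so (3) follows from \eqref{eq:kummer}.
Using \eqref{eq:kummer} once more, we see that the distance in question is at most
\[
c_1m[L]/(N-m)+mn.
\]
Since $c_1$ is independent of $N$ and $N$ is arbitrary, the theorem follows.
\end{proof}

\section{Reconstruction of the base field}\label{sec:rigidity}

In this section, we show that corestriction on Selmer groups measures ramification, and we use this to recover the topology of $\Kbar$.

\subsection{Norm indices}

Let $M/L$ be a cyclic extension of degree $p^r$.
We call it \textit{strongly ramified} if each layer $M_2/M_1$ of degree $p$ satisfies $v(gx-x)\geqslant 1/p$, for all $x\in O_{M_2}$ and $g\in\operatorname{Gal}(M_2/M_1)$.
Set
\[
\nu_T(M/L):=\frac{1}{[L]}\,\ell\big(H^1_f(L,T/p)/\cores H^1_f(M,T/p)\big).
\]
Below, $o(1)$ denotes a quantity which tends to zero for large $L$, uniformly in $M$, when $r$ is fixed.

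\begin{prop}\label{prop:norms}
\leavevmode
\begin{enumerate}
\item If $\epsilon>0$ and $\frd(M/L)\leqslant\epsilon$, then $\nu_T(M/L)\leqslant 3n\epsilon+o(1)$.
\item If $V$ is Panchishkin, then $\nu_T(M/L)=o(1)$.
\item If $V$ is not Panchishkin, then there exist $r\geqslant 1$ and $\eta>0$ such that $\nu_T(M/L)\geqslant\eta$ whenever $L$ is large and $M/L$ is strongly ramified of degree $p^r$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a finite extension $L_0$ of $K(\mu_p)$ and a $p$-divisible group over $O_{L_0}$ whose $p$-torsion is $\calh_1$.
Let $F$ be its formal group, and write $\Nm$ for the norm map $F(M)\to F(L)$.
Theorem \ref{thm:flat} and \eqref{eq:kummer}, applied to both $L$ and $M$, give
\begin{equation}\label{eq:nu}
\nu_T(M/L)=\frac{1}{[L]}\,\ell\big(F(L)/(pF(L)+\Nm F(M))\big)+o(1).
\end{equation}
The group $F$ is multiplicative if and only if $\calh_1^\circ$ has order $p^d$, that is, $\calg^\circ$ has height $d$.
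By Sections \ref{subsec:bk} and \ref{subsec:pdiv}, this happens if and only if $V$ is Panchishkin.

For (1), choose $z\in M$ of trace $1$ with $v(z)\geqslant-\epsilon$ (see \cite[Chapter III, Proposition 7]{Ser}).
Let $y\in F_a(L)$ with $a\geqslant 3\epsilon$, and let $zy\in F_{a-\epsilon}(M)$ be obtained by multiplying its coordinates by $z$.
Modulo terms of degree at least two, $\Nm$ is the trace.
Hence $\Nm(zy)$ and $y$ agree modulo $F_{2a-2\epsilon}(L)\subset F_{a+\epsilon}(L)$.
By successive approximation, $F_{3\epsilon}(L)$ is contained in $\Nm F(M)$.
Now (1) follows from \eqref{eq:count} and \eqref{eq:nu}.

For (2), the group scheme $\calh_1^\circ$ is multiplicative with constant generic fibre, so it is isomorphic to $\mu_p^d$.
Thus $F(L)/p\simeq(O_L^\times/p)^d$, compatibly with norms.
By local class field theory, the cokernel of the norm on this group has length at most $d$.

For (3), let $\overline{F}$ be the quotient of $F$ by its multiplicative part.
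It has positive dimension $\bar d$, and $F(L)\to\overline{F}(L)$ is surjective because $F\to\overline{F}$ is formally smooth.
On the special fibre of $\overline{F}$, some iterate of the Verschiebung, say the $r$-th, has zero differential.
Since $[p^r]$ is the composite of this iterate with the $r$-th iterate of the Frobenius, the power series $[p^r](X)$ on the special fibre involve only the $X_i^{p^{r+1}}$.
Set $\rho:=\min(1/p,1/e_{L_0})$ and $a:=\rho/p^{r+1}$.
Then
\[
[p^r]\,\overline{F}_a(M)\subset\overline{F}_\rho(M).
\]

Let $M/L$ be strongly ramified of degree $p^r$.
In each layer, the conjugates of a point agree modulo $\overline{F}_\rho(M)$.
So $\Nm(x)\equiv[p^r]x$ modulo $\overline{F}_\rho(M)$ for every $x\in\overline{F}(M)$.
It follows that $\Nm$ induces a map
\[
\overline{F}(M)/\overline{F}_a(M)\longrightarrow\overline{F}(L)/\overline{F}_\rho(L).
\]
By \eqref{eq:count}, the source has length at most $\bar d\rho[L]/p$, and the target has length at least $\bar d(\rho-1/e_L)[L]$.
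If $e_L\geqslant 6/\rho$, we deduce that $F(L)/\Nm F(M)$ has length at least $\rho[L]/3$.
This group is killed by $p^r$, so its reduction modulo $p$ has length at least $\rho[L]/(3r)$.
By \eqref{eq:nu}, we may take $\eta:=\rho/(4r)$.
\end{proof}

\subsection{Ramification in \texorpdfstring{$\ZZ_p$}{Zp}-extensions}

Set $\frn_L:=\{x\in L: v(x)>1/(p-1)\}$.
Let $\psi\colon G_L\to\ZZ_p$ be a character which is surjective on inertia, and let $L_i$ be the layer of degree $p^i$ of the extension cut out by $\psi$.
View $\psi$ as a character of $L^\times$, and define $\sigma=\sigma(\psi)\geqslant 0$ by
\[
\psi(1+\frn_L)=p^\sigma\ZZ_p.
\]

\begin{lem}\label{lem:tower}
For $0\leqslant j\leqslant\sigma$, we have $\frd(L_{\sigma-j}/L)\leqslant 2p^{-j}$.
For $i>\sigma$, the extension $L_{i+1}/L_i$ is strongly ramified.
\end{lem}

\begin{proof}
Write $e=e_L$.
Let $b_i\geqslant 1$ be the largest integer $b$ such that $\psi(1+\mathfrak{m}_L^b)\supset p^i\ZZ_p$.
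These are the upper ramification breaks of the tower (see \cite[Chapter XV, Section 2]{Ser}).
Taking $p$-th powers of units gives $b_{i+1}\geqslant\min(pb_i,b_i+e)$.
By definition, $b_i>e/(p-1)$ if and only if $i\geqslant\sigma$.
Hence $b_{i+1}\geqslant pb_i$ for $i<\sigma$, and $b_{i+1}\geqslant b_i+e$ for $i\geqslant\sigma$.

The first claim is trivial for $j=\sigma$.
For $j<\sigma$, we get $b_{\sigma-1-j}\leqslant ep^{-j}$, and the conductor-discriminant formula gives
\[
\frd(L_{\sigma-j}/L)\leqslant(b_{\sigma-1-j}+1)/e\leqslant 2p^{-j}.
\]
For $i>\sigma$, the last lower break of $L_{i+1}/L$ is at least $p^i(b_i-b_{i-1})\geqslant p^ie$.
The corresponding ramification group is $\operatorname{Gal}(L_{i+1}/L_i)$, and $L_{i+1}$ has absolute ramification index $p^{i+1}e$.
This proves the second claim.
\end{proof}

\subsection{Isomorphisms of Galois groups}

Let $\alpha\colon G_K\iso G_{K'}$ be an isomorphism of profinite groups.
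By local class field theory, $\alpha$ preserves inertia groups, the cyclotomic character and the degrees $[L]$.
It also induces an equivariant isomorphism $\Kbar^\times\iso\Kbar{}'^{\times}$ preserving valuations (see \cite[Proposition 1.2.1]{Moc04}).
Taking logarithms of units, we obtain an equivariant $\QQ_p$-linear bijection
\[
f\colon\Kbar\iso\Kbar{}',
\]
which need not be continuous.
Hoshi's criterion \cite{Hos} states that $\alpha$ is geometric if and only if the pullback along $\alpha$ of every Hodge--Tate representation is Hodge--Tate.
In particular, $\alpha$ is geometric as soon as its restriction to an open subgroup is.

\begin{thm}\label{thm:rigidity}
There exists a de Rham lattice $T'$ over $K'$ such that $\alpha$ matches the Selmer groups of $T$ and $T'$ if and only if $V$ is Panchishkin or $\alpha$ is geometric.
\end{thm}

\begin{proof}
If $\alpha$ is geometric, take $T'$ to be the transport of $T$.
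If $V$ is Panchishkin, set $T^+:=T\cap V^+$.
By Theorem \ref{thm:flat}, the group $H^1_f(L,T/p)$ is at distance $o([L])$ from $H^1(L,T^+/p)$.
So we may take $T':=\ZZ_p(1)^d\oplus\ZZ_p^{n-d}$, with any linear isomorphism $T/p\iso T'/p$ carrying $T^+/p$ to $\FF_p(1)^d$.

Conversely, suppose that $\alpha$ matches the Selmer groups of $T$ and $T'$, and that $V$ is not Panchishkin.
Corestriction is defined by group theory, so for each fixed degree $p^r$,
\begin{equation}\label{eq:match}
\nu_T(M/L)=\nu_{T'}(M'/L')+o(1).
\end{equation}
Let $r$ and $\eta$ be given by Proposition \ref{prop:norms} (3) for $T$.
By Lemma \ref{lem:tower}, there are strongly ramified extensions of degree $p^r$ over arbitrarily large fields.
So \eqref{eq:match} and Proposition \ref{prop:norms} (2) show that $T'[1/p]$ is not Panchishkin either.

Choose $j$ with $6np^{-j}<\eta/2$.
Let $L$ be large, let $\psi\colon G_L\to\ZZ_p$ be surjective on inertia, and let $\psi'$ be the corresponding character of $G_{L'}$.
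Write $\sigma:=\sigma(\psi)$ and $\sigma':=\sigma(\psi')$, and suppose that $\sigma'>\sigma+r+j$.
By Lemma \ref{lem:tower}, the extension $L_{\sigma+1+r}/L_{\sigma+1}$ is strongly ramified, whereas $\frd(L'_{\sigma+1+r}/L'_{\sigma+1})\leqslant 2p^{-j}$.
Proposition \ref{prop:norms} then gives
\[
\nu_T(L_{\sigma+1+r}/L_{\sigma+1})\geqslant\eta,\qquad \nu_{T'}(L'_{\sigma+1+r}/L'_{\sigma+1})\leqslant\eta/2+o(1).
\]
This contradicts \eqref{eq:match}, and the required size of $L$ is independent of $\psi$ because $L_{\sigma+1}\supset L$.
Exchanging the roles of $T$ and $T'$, we obtain an integer $c_3$ such that
\[
|\sigma(\psi)-\sigma(\psi')|\leqslant c_3\quad\textrm{for all large } L \textrm{ and all } \psi.
\]

Let $\lambda$ be a nonzero $\QQ_p$-linear form on $L$.
After scaling, $\lambda\circ\log$ maps $O_L^\times$ onto $\ZZ_p$, so it extends to a character $\psi$ as above.
Then $\lambda(\frn_L)=p^{\sigma(\psi)}\ZZ_p$ and $\lambda(f^{-1}(\frn_{L'}))=p^{\sigma(\psi')}\ZZ_p$.
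As $\lambda$ is arbitrary, duality of lattices gives
\[
p^{c_3}\frn_{L'}\subset f(\frn_L)\subset p^{-c_3}\frn_{L'}\quad\textrm{for all large } L.
\]

We finish as in \cite[Section 3]{Moc12}.
These uniform bounds show that $f$ extends to an equivariant $\QQ_p$-linear homeomorphism between the completions of $\Kbar$ and $\Kbar{}'$.
So, for any representation $V_1$ and any $i\in\ZZ$, the $\QQ_p$-dimension of $(C(i)\otimes V_1)^{G_K}$ is preserved by $\alpha$.
Hence $\alpha$ preserves Hodge--Tate representations, and it is geometric by Hoshi's criterion.
\end{proof}

\subsection{Abelian varieties and curves}

Call an abelian variety $A$ over $K$ \textit{ordinary} if the abelian part of its semistable reduction, over a finite extension, is ordinary.
By Raynaud's uniformisation and \cite{Tat}, this is equivalent to $V_pA$ being Panchishkin.

\begin{cor}\label{cor:abelian}
Let $A/K$ and $A'/K'$ be abelian varieties, with $A$ not ordinary.
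If there is an $\alpha$-equivariant isomorphism of groups $A(\Kbar)\iso A'(\Kbar{}')$, then $\alpha$ is geometric.
\end{cor}

\begin{proof}
The Galois module $A(\Kbar)$ determines $A[p]$ and the Kummer maps $A(L)\to H^1(L,A[p])$.
Their images are the groups $H^1_f(L,T_pA/p)$, by \cite[Example 3.11]{BK}.
So Theorem \ref{thm:rigidity} applies.
\end{proof}

\begin{rem}
The hypothesis on $A$ cannot be dropped.
Every $\alpha$ induces an isomorphism $\Kbar^\times/q^\ZZ\iso\Kbar{}'^{\times}/q'^{\,\ZZ}$ between the points of two Tate curves, where $q'$ is the image of $q$.
\end{rem}

For a hyperbolic curve $X/K$, let $\Delta_X$ be the maximal pro-$p$ quotient of $\pi_1(X_{\Kbar})$.
Let $\Pi_X$ be the corresponding quotient of $\pi_1(X)$, which is an extension of $G_K$ by $\Delta_X$.

\begin{cor}\label{cor:curves}
Let $p$ be odd, and let $X/K$ and $X'/K'$ be hyperbolic curves.
Let $\gamma\colon\Pi_X\iso\Pi_{X'}$ be an isomorphism which induces a bijection between the decomposition groups of the closed points of the smooth compactifications.
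Then, up to an inner automorphism, $\gamma$ is induced by an isomorphism of schemes $X\iso X'$.
\end{cor}

\begin{proof}
The Galois group of a $p$-adic field has no nontrivial topologically finitely generated closed normal subgroup of infinite index (see \cite[Theorem 1.7]{Moc12}).
Hence $\gamma(\Delta_X)=\Delta_{X'}$, and $\gamma$ induces an isomorphism $\alpha\colon G_K\iso G_{K'}$.
By Mochizuki's relative theorem \cite[Theorem A]{Moc99}, an isomorphism of these fundamental groups over a common base field comes from an isomorphism of curves.
So it is enough to show that $\alpha$ is geometric.
For this we may replace $\Pi_X$ by an open subgroup.
By Lemma \ref{lem:cover} below, we may thus assume that the Jacobian $J$ of the compactification of $X$ is not ordinary.

The inertia groups of the cusps are the nontrivial intersections of decomposition groups with $\Delta_X$, so $\gamma$ preserves them.
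The Tate module $T_pJ$ is the quotient of $\Delta_X^{\mathrm{ab}}$ by these groups.
Hence $\gamma$ induces an $\alpha$-equivariant isomorphism $T_pJ\iso T_pJ'$.

For $x_1,x_2\in X(M)$, the decomposition groups give two sections over $G_M$.
Their difference in $H^1(M,T_pJ)$ is the Kummer class of $[x_1]-[x_2]$, so $\gamma$ preserves the set of these classes.
Every point of $J(L)$ is a sum of such differences over some finite extension $M/L$.
Therefore the corestrictions of these classes span $H^1_f(L,V_pJ)$.
It follows that $\alpha$ matches the Selmer groups of $T_pJ$ and $T_pJ'$, and Theorem \ref{thm:rigidity} applies.
\end{proof}

It remains to produce the covering, for which we follow Lepage \cite{Lep}.

\begin{lem}\label{lem:cover}
For odd $p$, some open subgroup of $\Pi_X$ corresponds to a curve whose compactification has a non-ordinary Jacobian.
\end{lem}

\begin{proof}
Every open subgroup of $\Delta_X$ is the geometric part of an open subgroup of $\Pi_X$, so we may work over $\Kbar$.
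After passing to a covering, we may assume that the compactification $\overline{X}$ has genus at least $2$.

A class $\lambda\in H^1(\overline{X}_{\Kbar},\ZZ_p(1))=\operatorname{Hom}(T_pJ,\ZZ_p(1))$ defines a homomorphism to $\mathbb{G}_m$ from an open analytic subgroup of $J_C$, and the coverings attached to $\lambda$ are the pullbacks of the Kummer coverings on this subgroup (see \cite{Tat, Far}).
Let $\omega_\lambda$ be the invariant differential obtained by pulling back $d\log$.
Using the Abel--Jacobi map at a point $x\in\overline{X}(C)$, we see that on a small disc around $x$ the class $\lambda$ is the Kummer class of a unit $\phi$ with $d\phi/\phi=\omega_\lambda$.

By the Hodge--Tate decomposition, the $\omega_\lambda$ span $H^0(\overline{X}_C,\Omega^1)$.
They form a $\ZZ_p$-module, so they are Zariski dense in this space.
The canonical system has no base points, so by Bertini's theorem we can choose $\lambda$ and $x$ such that $\omega_\lambda$ has a simple zero at $x$.
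Then $\phi$ has ramification index $2$ at $x$.

By \cite[Section 2.2]{Lep}, for large $i$, the $\mu_{p^i}$-covering attached to $\lambda$ has a point of type $2$ with residue curve $y^p-y=z^2$.
This curve has genus $(p-1)/2>0$ and $p$-rank $0$.
Having positive genus, it occurs in the stable reduction of a connected component of the covering.
The Jacobian of that component is therefore not ordinary.
\end{proof}

\end{document}
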